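\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\bc}{\mathbb C}
\newcommand{\br}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\DD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dGa}{\mathfrak R_{\operatorname{disc}}(\Ga)}
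\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{The sharp exponent for circular rigidity of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga<\PSL_2(\bc)$ be a Zariski dense Kleinian group with limit set $\La$ and critical exponent $\delta_\Ga$. Let $\rho:\Ga\to\PSL_2(\bc)$ be a discrete faithful Zariski dense representation with boundary map $f:\La\to\bS^2$.

We show that if $\delta_\Ga>1/4$ and $f$ takes concyclic points to concyclic points, then $\rho$ is a conjugation by a M\"obius transformation. Kim and Oh proved this for finitely generated groups with disconnected ordinary set, all of which have $\delta_\Ga\ge1$. The range $\delta_\Ga>1/4$ is optimal: there are counterexamples of every exponent in $(0,1/4]$.

The main step is a stable intersection theorem for $\La^4$ which requires no perturbation of the group. It is proved by an entropy and drift argument.
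\end{abstract}

\maketitle

\section{Introduction}

Let $\Ga<\PSL_2(\bc)$ be a Kleinian group, that is, a discrete torsion-free subgroup. We do not assume that it is finitely generated. Write $\La\subset\bS^2$ for its limit set and $\Omega=\bS^2-\La$ for its ordinary set. The critical exponent $\delta_\Ga$ is the abscissa of convergence of $\sum_{\ga\in\Ga}e^{-sd(o,\ga o)}$, where $o\in\mathbb H^3$. Zariski density is understood over $\br$; for $\Ga$ it means that $\La$ lies in no circle.

Let $\dGa$ be the set of discrete faithful representations $\rho:\Ga\to\PSL_2(\bc)$. A \emph{boundary map} of $\rho$ is a $\rho$-equivariant continuous embedding $f:\La\to\bS^2$. We call $\rho$ a \emph{conjugation} if it is induced by a M\"obius transformation of $\bS^2$, possibly orientation reversing.

Mostow's proof of rigidity for lattices \cite{Mo} shows that the boundary map is conformal. When $\La\ne\bS^2$, a substitute for conformality is the requirement that $f$ send each \emph{circular slice} $C\cap\La$, where $C$ is a circle, into a circle. In answer to a question of McMullen, Kim and Oh \cite[Theorem 1.1]{KO1} proved that this forces a Zariski dense $\rho$ to be a conjugation, provided $\Ga$ is Zariski dense and finitely generated and $\Omega$ is disconnected. They later obtained measure theoretic and higher dimensional versions \cite{KO2}; see also the survey \cite{Oh}.

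These results all need a \emph{doubly stable} circle: a circle $C$ such that $\#\limsup(C_i\cap\La)\ge2$ whenever $C_i\to C$. Every circle near such a $C$ meets $\La$, which is possible only if $\dim_H\La\ge1$. In this paper we dispense with double stability and find exactly which critical exponents guarantee rigidity.

\subsection*{Circular slices}
Let $\mathcal C_\La$ be the space of circles that meet $\La$.

\begin{theorem}\label{main}
Let $\Ga<\PSL_2(\bc)$ be a Zariski dense Kleinian group with
$$\delta_\Ga>1/4,$$
and let $\rho\in\dGa$ be Zariski dense with boundary map $f$. Then exactly one of the following holds:
\begin{enumerate}
\item $\rho$ is the conjugation by a M\"obius transformation $g$, and $f=g|_\La$;
\item the circles containing four points of $\La$ whose images under $f$ are not concyclic form a dense subset of $\mathcal C_\La$.
\end{enumerate}
Thus, if $f(C\cap\La)$ lies in a circle for all $C$ in some non-empty open subset of $\mathcal C_\La$, then $\rho$ is a conjugation.
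\end{theorem}

\begin{rmk}
\begin{enumerate}
\item If $\Ga$ is finitely generated and $\Omega\ne\emptyset$, then $\La$ has zero area by the solution of the Ahlfors measure conjecture, and so $\delta_\Ga=\dim_H\La$ by \cite{BJ}. If $\Omega$ is disconnected, this number is at least $1$. Hence Theorem \ref{main} contains \cite[Theorem 1.1]{KO1}.
\item The theorem applies to every Zariski dense group with a parabolic element, since then $\delta_\Ga\ge1/2$. It also applies to every Zariski dense Schottky group with $\dim_H\La>1/4$.
\item Under double stability, Kim and Oh show in addition that, unless $\rho$ is a conjugation, the \emph{union} of the slices mapped into circles is a small subset of $\La$ (\cite[Theorem 4.3]{KO1}, \cite{KO2}). That statement cannot extend to our range. If $\dim_H\La<1$, every limit point lies on a circle which meets $\La$ nowhere else.
\end{enumerate}
\end{rmk}

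\subsection*{Tetrahedra of zero-volume and cross ratios}
Four distinct points are concyclic exactly when their cross ratio is real, or equivalently when they span an ideal tetrahedron of zero volume. In the language of McMullen's question, we obtain:

\begin{cor}
Let $\Ga,\rho,f$ be as in Theorem \ref{main}. Suppose that $f$ takes each zero-volume ideal tetrahedron with vertices in $\La$ to a zero-volume tetrahedron; equivalently, that real cross ratios remain real. Then $f$ is the restriction of a M\"obius transformation.
\end{cor}

\subsection*{Sharpness}
For $m\ge2$, let $\mathcal S_m\subset\PSL_2(\bc)^m$ be the open set of tuples that freely generate a Schottky group, equipped with Haar measure.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item For almost every group in $\mathcal S_m$ with $\delta_\Ga<1/4$, no four points of $\La$ are concyclic.
\item For every $s\in(0,1/4]$ there are a Zariski dense Kleinian group $\Ga$ with $\delta_\Ga=s$ and a Zariski dense $\rho\in\dGa$, not a conjugation, whose boundary map sends every circular slice into a circle.
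\end{enumerate}
\end{theorem}

So circular rigidity holds for all Zariski dense Kleinian groups of a given exponent $s\in(0,2]$ if and only if $s>1/4$.

\subsection*{On the proof of Theorem \ref{main}}
Concyclic quadruples form a real hypersurface in $(\bS^2)^4$, and $\dim_H\La^4>1$ when $\delta_\Ga>1/4$. The difficulty is to show that this particular hypersurface meets $\La^4$ away from the diagonals, and does so stably. Once this is known, we follow Kim and Oh in using the self-joining $(\operatorname{id}\times\rho)(\Ga)$. Its Zariski density lets us prescribe independently the arguments of a cross ratio and of its image.

Stable intersections of Cantor sets under a dimension hypothesis were obtained by Moreira and Yoccoz \cite{MY}, and in the conformal setting by Ara\'ujo, Moreira and Zamudio \cite{AMZ}. We borrow their renormalization viewpoint. However, those proofs perturb the Cantor sets, which is not allowed here. For a fixed nonlinear system, Algom, Rodriguez Hertz and Wang \cite{ARW} prove absolute continuity of convolutions and projections. This gives sets of positive measure, but does not say that a prescribed value is attained.

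Our argument has two parts.
\begin{enumerate}
\item In Section \ref{s:ren} we choose a finite set of renormalizations in $\Ga^4$ under which approximate solutions of a nearly linear equation multiply on average and do not concentrate in codimension two. This uses Marstrand's argument at many scales, in the manner of Hochman and Shmerkin \cite{HS}.
\item In Section \ref{s:drift} we show that approximate solutions which have multiplied for a long time have equidistributed errors, and hence go on multiplying. The mechanism is modeled on the high entropy method of Einsiedler and Katok \cite{EK} and the exponential drift of Benoist and Quint \cite{BQ}. Here there is no invariant or stationary measure; exponential growth takes its place.
\end{enumerate}

\subsection*{Question}
The groups constructed for Theorem \ref{sharp}(2) are infinitely generated. By Theorem \ref{sharp}(1), the constant $1/4$ cannot be lowered for Schottky groups either. Is there a \emph{finitely generated} counterexample with $\delta_\Ga$ exactly $1/4$? We do not settle this.

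\section{Renormalization along the limit set}\label{s:ren}

In this section and the next, $\Ga$ is Zariski dense, $\delta_\Ga>1/4$, and $0,\infty\in\La$. Let $\D$ be the open unit disc, $\DD=\D^4$ and $\one=(1,1,1,1)$. We use the Euclidean norm on $\bc^4$. Products and quotients of vectors, and the action of $\Ga^4$, are coordinatewise. For holomorphic $F$, put $\nabla F=(\partial_1F,\dots,\partial_4F)$. We write
$$[c,\lambda,\zeta](z)=c+\frac{\lambda z}{1-\zeta z}$$
for a M\"obius map, or for a quadruple of them when $c,\lambda,\zeta\in\bc^4$.

For $0<r<1/100$, set
$$\cY=\{F:\DD\to\bc\text{ holomorphic}: F(0)=0,\ |\nabla F-\one|\le r\}.$$
This space is compact for locally uniform convergence, and $|F|\le5$ for $F\in\cY$. A \emph{model function} is an element of $\cY$ of the form
$$F_{\omega,\zeta}=\sum_{l=1}^4\omega_lZ_l,\qquad Z_l=\frac{z_l}{1-\zeta_lz_l}.$$
Necessarily $|\omega-\one|\le r$ and $|\zeta_l|\le1/2$.

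An \emph{alphabet of ratio $q$} is a finite set $\cA$ with the following data for each letter $a$: a vector $\omega_a\in\bc^4$, and an element $g_a=[c_a,\lambda_a,\zeta_a]\in\Ga^4$ with $g_a(\overline\DD)\subset\frac12\DD$. For $F\in\cY$ define
$$F\cdot a=q^{-1}\bigl(F\circ g_a-F(c_a)\bigr),\qquad p_a(F)=\chi\bigl(r/10-|\nabla F(0)-\omega_a|\bigr),$$
where $\chi(x)=e^{-1/x}$ for $x>0$ and $\chi(x)=0$ otherwise. This section proves:

\begin{prop}\label{alphabet}
There are $\sigma\in(0,7]$ and $0<b<\min(1,\sigma)$ with the following property. For every $\e>0$ there are $r$ and alphabets of arbitrarily small ratio $q$ such that, for all $F\in\cY$:
\begin{enumerate}
\item[(A1)] if $p_a(F)>0$, then $F\cdot a\in\cY$;
\item[(A2)] $q\sum_ap_a(F)\ge2q^{-\sigma+\e}$;
\item[(A3)] for each $t\in\br$, at most $q^{-\sigma-\e}$ letters satisfy $|t+\re F(c_a)|\le7q$;
\item[(A4)] if $F=F_{\omega,\zeta}$, and $G=\sum_l(\alpha_lZ_l+\beta_lZ_l^2)$ with $\alpha,\beta\in\bc^4$ is not a real multiple of $F$, then each level set of $(\re F,\re G)$ meets $g_a(\overline\DD)$ for at most $q^{-\sigma+b}$ letters;
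\item[(A5)] each ball of radius $10q$ contains $\zeta_a$ for at most $q^{-\e}$ letters.
\end{enumerate}
\end{prop}

\subsection*{Mixing and approximate similarities}
We use the following case of a theorem of Dang \cite[Theorem 1.4]{Da}. It applies because the rotation group $M=(\bS^1)^d$ is connected and abelian. The case $d=1$ is due to Maucourant and Schapira \cite{MS}.

\begin{theorem}\label{mixing}
Let $d\in\{1,2\}$, and let $\Delta<\PSL_2(\bc)^d$ be discrete and Zariski dense, with limit set $\La_\Delta\subset(\bS^2)^d$. Let $u\in\br_{>0}^d$ be an interior vector of its limit cone; such vectors exist. Then right translation by $a_t=(z\mapsto e^{-tu_k}z)_{k\le d}$ is topologically mixing on
$$\{[g]\in\Delta\backslash\PSL_2(\bc)^d: g(0,\dots,0),\ g(\infty,\dots,\infty)\in\La_\Delta\}.$$
\end{theorem}

Suppose that $(0,\dots,0)$ and $(\infty,\dots,\infty)$ lie in $\La_\Delta$, and let $O$ be a neighborhood of the identity. By mixing and the compactness of $M$, the group $\Delta$ meets $Oa_tmO$ for all large $t$ and all $m\in M$. So, given $\e>0$, for all large $t$ and all angles $\varphi_k$ there is $([c_k,\lambda_k,\zeta_k])_{k\le d}\in\Delta$ with
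\begin{equation}\label{steer}
|c_k|<\e,\qquad|\zeta_k|<\e,\qquad|\lambda_ke^{tu_k-i\varphi_k}-1|<\e.
\end{equation}

Call $g$ an \emph{$\e$-similarity of ratio $\lambda$} if $g(\overline\D)\subset\D$ and $|\log(g'/\lambda)|\le\e$ on $\overline\D$. Under composition, ratios multiply and errors add. The case $d=1$ of \eqref{steer} gives:

\begin{cor}\label{similar}
For every $\e\in(0,1)$ there is $\kappa>0$ such that, for each $\lambda\in\bc$ with $0<|\lambda|\le\kappa$, the group $\Ga$ contains an $\e$-similarity $h_\lambda$ of ratio $\lambda$ with $h_\lambda(\overline\D)\subset\e\D$.
\end{cor}

\subsection*{A regular subset of the limit set}
The next two lemmas are standard (cf.\ \cite{BJ}) and do not use $\delta_\Ga>1/4$.

\begin{lemma}\label{discrete}
Let $C\ge1$, $0<s<1$, and let $B$ be a disc of radius $Cs$. Among the elements $[c,\lambda,\zeta]\in\Ga$ with $|c|,|\zeta|\le1$ and $s/C\le|\lambda|\le Cs$, the number with $c\in B$, and the number with $\zeta\in B$, are bounded in terms of $C$ and $\Ga$.
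\end{lemma}

\begin{proof}
In the upper half-space, such an element moves $o=(0,1)$ to within bounded distance of $(c,s)$. Discreteness gives the first bound. The second follows in the same way, because $z\mapsto1/z$ conjugates $[c,\lambda,\zeta]^{-1}$ to $[\zeta,\lambda,c]$.
\end{proof}

\begin{lemma}\label{ifs}
For $0<s<\delta_\Ga$ there is a finite set $S\subset\Ga$ such that the discs $g(\overline\D)$, $g\in S$, are disjoint and contained in $\frac12\D$, and the attractor $K$ of $S$ has $\dim_HK>s$.
\end{lemma}

\begin{proof}
Fix $s'\in(s,\delta_\Ga)$. For arbitrarily large $T$, at least $e^{s'T}$ elements $\ga$ satisfy $T\le d(o,\ga o)\le T+1$. The points $\ga^{\pm1}o$ accumulate only on $\La$, and $\Ga$ moves any limit point close to $0$, and also close to $\infty$. By compactness, multiplying $\ga$ on both sides by elements of a fixed finite set brings it to the form $[c,\lambda,\zeta]$ with $|c|,|\zeta|\le1/4$ and $|\lambda|\asymp e^{-T}$. By Lemma \ref{discrete} we can select $\gg e^{s'T}$ of these elements with disjoint images of $\overline\D$. For large $T$ they satisfy $\sum_g\inf_\D|g'|^s>1$, and Bowen's formula applies.
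\end{proof}

Fix such a $K$ with $\dim_HK>1/4$, and put $D=4\dim_HK$ and $\sigma=D-1$. The set $K$ is Ahlfors regular \cite{MU}. Hence $K^4$ carries a product probability measure $\mu$ with $\mu(B(x,R))\asymp R^D$ for $x\in K^4$ and $R\le10$. By bounded distortion, there is $C_0$ such that for all $x\in K$ and all small $s>0$, some $g\in\Ga$ satisfies
\begin{equation}\label{cyl}
x\in g(\overline\D)\subset\tfrac12\D,\qquad s/C_0\le|g'|\le s/10\ \text{ on }\overline\D.
\end{equation}

\subsection*{Projections}
Equip $\Theta=\{u\in\bc^4:1\le|u_l|\le2\text{ for all }l\}$ with normalized Lebesgue measure, and let $\pi_u(z)=\re\sum u_lz_l$. Let $\Sigma$ be the set of unit vectors $\eta\in\bc^4$ with $\re\sum\eta_l=0$, that is, real-orthogonal to $\one$.

\begin{lemma}\label{proj}
Let $(\Pi_u,m)$ be either $(\pi_u,1)$ or $((\pi_u,\pi_{u\eta}),1+\sigma/8)$, where $\eta\in\Sigma$. For each $\e>0$ there is $r_*(\e)>0$, independent of $\eta$, such that for all small $s$ there is a set $\mathcal G\subset\Theta\times K^4$ of measure at least $3/4$ with the following property.

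If $\Psi$ is a $C^1$ map on $\DD$ with $\|d\Psi-\Pi_u\|\le r_*(\e)$, and $B$ is a ball of radius $s$, then every $s$-separated subset of $\{x:(u,x)\in\mathcal G,\ \Psi(x)\in B\}$ has at most $s^{m-D-\e}$ points.
\end{lemma}

\begin{proof}
Let $|z|\le R$ and $0<\tau<1$. The measure of $\{u:|\pi_u(z)|\le\tau R\}$ is $\ll\tau R/|z|$. Since $\operatorname{dist}(\eta z,\br z)\ge\min_l|z_l|$, the further condition $|\pi_{u\eta}(z)|\le\tau R$ improves this bound by the factor $\min(1,\tau R/\min_l|z_l|)$. In both cases,
$$\Leb\{u\in\Theta:|\Pi_u(z)|\le\tau R\}\ll\tau^m\prod_l(R/|z_l|)^{1/4+\sigma/8}.$$
As $1/4+\sigma/8<\dim_HK$, integration gives, for $x\in K^4$ and $R\le10$,
\begin{equation}\label{marstrand}
\int_\Theta\mu\{x'\in B(x,R):|\Pi_u(x'-x)|\le\tau R\}\,du\ll\tau^mR^D.
\end{equation}

Let $\varrho=r_*(\e)$ be a sufficiently small power of $1/2$, and define $N$ by $\varrho^{N+1}<s\le\varrho^N$. Below, $C$ is independent of $\varrho$ and $s$. Call $k\in\{0,\dots,N-1\}$ \emph{heavy} for $(u,x)$ if
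$$\mu\{x'\in B(x,10\varrho^k):|\Pi_u(x'-x)|\le100\varrho^{k+1}\}>\varrho^{m-\e/3+kD}.$$
By \eqref{marstrand}, each $k$ is heavy with probability at most $C\varrho^{\e/3}$. For small $\varrho$, the set $\mathcal G$ of pairs with at most $\e N/6$ heavy indices therefore has measure at least $3/4$.

Fix $u,\Psi,B$ and one of the at most $2^N$ possible sets of heavy indices. Consider the points $x\in\Psi^{-1}(B)$ having that set of heavy indices. Two such points in one dyadic cube of side $\varrho^k$ satisfy
$$|\Pi_u(x-x')|\le2s+3\varrho^{k+1}\le5\varrho^{k+1}.$$
If $k$ is not heavy, the lower bound on $\mu(B(x',\varrho^{k+1}))$ shows that these points meet at most $C\varrho^{m-D-\e/3}$ subcubes of side $\varrho^{k+1}$. If $k$ is heavy, they meet at most $C\varrho^{-D}$ subcubes. Since $m\le2$, the set in the statement meets $\ll(2C)^N\varrho^{N(m-D-2\e/3)}$ cubes of side $\varrho^N$. Each cube holds $O_\varrho(1)$ points of an $s$-separated set. It remains to require $2C\le\varrho^{-\e/6}$ and to take $s$ small.
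\end{proof}

\subsection*{Proof of Proposition \ref{alphabet}}
We choose the constants in the following order. Let $r_1=r_*(\sigma/16)$, let $\eta^1,\dots,\eta^n$ be $r_1/10$-dense in $\Sigma$, and put $b=\sigma/(64n)$. Given $\e$, put
$$\e_1=\tfrac12\min(\e,b),\qquad r=10^{-3}\min(1,r_1,r_*(\e_1)),\qquad\e_2=r/(1000n).$$
Let $\kappa$ and $h_\lambda$ be given by Corollary \ref{similar} for $\e_2$. For a vector $\lambda$, write $h_\lambda=(h_{\lambda_l})_l$. Finally let $s\to0$. Implied constants may depend on all the earlier choices, but not on $s$.

\step{Step 1: Blocks.}
Fix $k\le n$. Apply Lemma \ref{proj} to $\pi_u$ with $\e_1$, and to $(\pi_u,\pi_{u\eta^k})$ with $\sigma/16$. For some $u^k\in\Theta$, the fibers of the two sets $\mathcal G$ over $u^k$ intersect in a set of measure at least $1/2$. Let $X_k$ be a maximal $s$-separated subset of this intersection. Then $\#X_k\gg s^{-D}$.

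For $x\in X_k$, choose $g\in\Ga^4$ by applying \eqref{cyl} to each coordinate. The \emph{$k$-block} of $x$ is
$$h_{\kappa u^k/2}\circ g\circ h_\lambda,\qquad\lambda_l=\frac{\kappa s}{C_0\,u^k_l\,g_l'(0)}.$$
Each of its coordinates is a $5\e_2$-similarity of the same positive ratio $q_1=\kappa^2s/(2C_0)$. Distinct $k$-blocks have disjoint images, all contained in $\e_2\DD$. A \emph{chain} is a composition $v=v_1\circ\dots\circ v_n$ in which $v_k$ is a $k$-block. There are $\gg s^{-nD}$ chains.

\step{Step 2: Counting chains.}
Let $F,G$ be holomorphic on $\DD$ with $|\nabla F-\one|\le2r$, and let $I,I'$ be intervals of length $O(s^n)$. We claim:
\begin{enumerate}
\item[(a)] The number of chains $v$ such that $v(\DD)$ meets $\{\re F\in I\}$ is $\ll s^{-n(\sigma+\e_1)}$.
\item[(b)] Suppose that $|\nabla G/\nabla F-\eta|\le r$ on $\DD$ for some $\eta\in\Sigma$. Then the number of chains $v$ such that $v(\DD)$ meets $\{\re F\in I,\ \re G\in I'\}$ is $\ll s^{-n(\sigma+\e_1)+\sigma/16}$.
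\end{enumerate}
Fix $v_1,\dots,v_{k-1}$. The differential of
$$\Psi=2\kappa^{-1}q_1^{1-k}\,\re F\circ v_1\circ\dots\circ v_{k-1}\circ h_{\kappa u^k/2}$$
is within $10r$ of $\pi_{u^k}$. The points $x\in X_k$ that can give $v_k$ have $\Psi(x)$ in an interval of length $O(s)$. By Lemma \ref{proj} there are $\ll s^{-\sigma-\e_1}$ of them, which proves (a).

For (b), choose $k$ with $|\eta-\eta^k|\le r_1/10$, and form $\Psi$ from the pair $(F,G)$. Its differential is within $r_1$ of $(\pi_{u^k},\pi_{u^k\eta^k})$. So at this index there are only $\ll s^{-\sigma+\sigma/16}$ choices.

\step{Step 3: The alphabet.}
Fix a finite $r/20$-dense subset of $\{|\omega-\one|\le r\}$. A letter is a triple $a=(v,v',\omega_a)$, where $v,v'$ are chains and $\omega_a$ lies in this subset. Set
$$g_a=v\circ v'\circ h_{\kappa/(2\omega_a)},\qquad q=\kappa q_1^{2n}/2\asymp s^{2n}.$$
The $l$-th coordinate of $g_a$ is an $11n\e_2$-similarity of ratio $q/\omega_{a,l}$. By the Schwarz lemma, $|\nabla F-\nabla F(0)|\le2r\e_2$ on $g_a(\DD)\subset\e_2\DD$. The chain rule now gives (A1).

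For each $F$, there are $\gg s^{-2nD}\asymp q^{-1-\sigma}$ letters of weight at least $\chi(r/20)$. This gives (A2). Applying (a) first to $F$ and then to $q_1^{-n}F\circ v$ bounds the count in (A3) by $O(q^{-\sigma-\e_1})$. For fixed $\omega_a$ the elements $g_a$ are distinct, so Lemma \ref{discrete} bounds the count in (A5) by $O(1)$.

\step{Step 4: Proof of (A4).}
Put $\eta(z)=\nabla G/\nabla F=(\alpha+2\beta Z)/\omega$. For a chain $v$, let $d_v$ be the distance from $\eta(v(0))$ to $\br\one$, attained at $\lambda_v\one$. Call $v$ \emph{regular} if the diameter of $\eta(v(\overline\DD))$ is less than $rd_v$.

If $v$ is regular, then (b) applies to $q_1^{-n}F\circ v$ and $q_1^{-n}d_v^{-1}(G-\lambda_vF)\circ v$. Using (a) for $v$ and (b) for $v'$, we find that the letters with regular $v$ contribute
\begin{equation}\label{gain}
\ll s^{-2n(\sigma+\e_1)+\sigma/16}\asymp q^{-\sigma-\e_1+2b}.
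\end{equation}

If $\beta=0$, all chains are regular, since $G\notin\br F$. Otherwise choose $l$ with $|\beta_l|$ maximal. If $v$ is not regular, then $|\im\eta_l|\ll|\beta_l|s^n$ on $v(\DD)$. Hence, on $v(\DD)$, the real part of
$$G_1=-i\beta_lZ_l/(|\beta_l|\omega_l)$$
lies in an interval of length $O(s^n)$ independent of $v$. The vector $\nabla G_1/\nabla F$ is constant, and has exactly one non-zero entry, of modulus close to $1$. Its distance $d$ to $\br\one$, attained at $\lambda\one$ say, is therefore at least $1/2$. Now use (b) for $v$, with the pair $F,\ (G_1-\lambda F)/d$, and use (a) for $v'$. We obtain the bound \eqref{gain} again. Since $\e_1\le b/2$, (A4) holds for small $s$. \qed

\section{Drift and stable zeros}\label{s:drift}

We now turn growth on average into an exact solution. The result is the following stable intersection theorem.

\begin{theorem}\label{zeros}
There are $t_*\in\br$ and $\e_*>0$ with the following property. If $\Phi:\DD\to\bc$ is holomorphic, $|\nabla\Phi-\one|\le\e_*$ and $|\re\Phi(0)-t_*|\le\e_*$, then $\re\Phi$ vanishes at some point of $\La^4\cap\DD$.
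\end{theorem}

Apply Proposition \ref{alphabet} with $\e=b\sigma/1000$, and put $\theta=q^{-\sigma+\e}>1$. We take $q$ so small that $q^{-\e}$ exceeds the absolute constants arising in Steps 2 and 3 below.

\subsection*{The growth operator}
A \emph{state} is a pair $x=(y,t)$, where $t\in\br$ and $y=(\mathbf a,F)$ lies in the compact space $\hat\cY=\cA^{-\mathbb N}\times\cY$. It represents the equation $t+\re F=0$, together with a record $\mathbf a$ of past letters. Write $p_a(x)=p_a(F)$. When this is positive, set
$$y\cdot a=(\mathbf aa,F\cdot a),\qquad x\cdot a=\bigl(y\cdot a,\ q^{-1}(t+\re F(c_a))\bigr).$$

For a word $w=a_1\cdots a_j$, write $g_w=g_{a_1}\circ\dots\circ g_{a_j}=[c_w,\lambda_w,\zeta_w]$. Note that $c_w\in\La^4\cap\frac12\DD$. Let $p_w(x)=\prod_kp_{a_k}(x\cdot a_1\cdots a_{k-1})$, understood as $0$ once a factor vanishes. It does not depend on $t$. If it is positive, then $x\cdot w$ is defined, and its real coordinate is
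\begin{equation}\label{tw}
t^w(x)=q^{-j}\bigl(t+\re F(c_w)\bigr).
\end{equation}
In this case (A1) and the chain rule give $q^j/2\le|g_{w,l}'|\le2q^j$ on $\D$. The maps $y\mapsto y\cdot w$, for $w\in\cA^j$, are injective and have disjoint images. A direct computation shows that $F_{\omega,\zeta}\cdot w=F_{\omega^+,\zeta^+}$, where
\begin{equation}\label{model}
\omega^+=\frac{q^{-j}\lambda_w\,\omega}{(\one-c_w\zeta)^2},\qquad\zeta^+=\zeta_w+\frac{\lambda_w\zeta}{\one-c_w\zeta}.
\end{equation}

For a positive measure $\nu$ on states, define
$$L\nu=\sum_a(x\mapsto x\cdot a)_*(p_a\nu),\qquad\|\nu\|=\int e^{-|t|}\,d\nu.$$
By \eqref{tw} we have $|t|\le q^j|t^w|+5$, and so
\begin{equation}\label{tight}
\int e^{-q^j|t|}\,dL^j\nu\le e^5(\#\cA)^j\|\nu\|.
\end{equation}
Call $\nu$ \emph{flat} if it is the product of a finite measure on $\hat\cY$ with Lebesgue measure on $\br$. By (A2),
\begin{equation}\label{flat}
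\text{if $\nu$ is flat, then $L\nu$ is flat and }\|L\nu\|\ge2\theta\|\nu\|.
\end{equation}

\subsection*{Growth forces flatness}

\begin{prop}\label{ancient}
Let $(\nu_{-j})_{j\ge0}$ be measures with $L\nu_{-j-1}=\nu_{-j}$, $\|\nu_0\|=1$ and $\|\nu_{-j}\|\le\theta^{-j}$. Then $\nu_0$ is flat.
\end{prop}

\begin{proof}
Let $x_0=(y_0,t_0)$ be a random state with law $\bP=e^{-|t|}\nu_0$. Almost surely, for every $j$ we have $x_0=x_{-j}\cdot w_j$ for a unique state $x_{-j}=(y_{-j},t_{-j})$ and a unique word $w_j=a_{-j}\cdots a_{-1}$. The law of $(x_{-j},w_j)$ is
\begin{equation}\label{law}
p_w(x)\,e^{-|t^w(x)|}\,d\nu_{-j}(x),\qquad w\in\cA^j.
\end{equation}

The function in each $x_{-j}$ is a model function. Indeed, it equals $F\cdot w$ with $F\in\cY$ and $w$ arbitrarily long. By Cauchy's estimate, $\nabla F$ varies by $O(q^{|w|})$ on $g_w(\DD)$. So the function is a limit of sums of M\"obius functions of the separate variables.

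Disintegrate $\nu_{-j}$ over $\hat\cY$ into measures $m^j_y$ on $\br$, normalized by $\int e^{-|t|}dm^j_y=1$, and write $m_y=m^0_y$. The weights do not depend on $t$. Hence uniqueness of disintegration gives, for almost every $y_0$ and all $j$,
\begin{equation}\label{equiv}
m_{y_0}\ \propto\ \bigl(t\mapsto t^{w_j}(y_{-j},t)\bigr)_*\,m^j_{y_{-j}}.
\end{equation}

Let $T_y<\br$ be the closed group of translations that preserve $m_y$ up to a scalar. It suffices to show that $T_y=\br$ almost surely. For then $m_y\propto e^{\lambda t}dt$ for some $\lambda=\lambda(y)\in\br$. By \eqref{tight}, $\int e^{-q^j|t|}dm_y<\infty$ for all $j$ and almost all $y$, which forces $\lambda=0$.

Suppose, then, that $T_y\ne\br$ with positive probability. There are $R>0$, $\tau_0\in(0,1)$ and a compact set $E$ of states with $\bP(E)>0$ such that
$$|t|\le R\quad\text{and}\quad T_y\cap[-\tau_0,\tau_0]=\{0\}\qquad\text{for }(y,t)\in E.$$
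Put $\bP_E=\bP(\,\cdot\mid E)$. All entropies $H$ below are taken with respect to $\bP_E$, with logarithms to base $1/q$. We always take $j$ large, so that $|t_{-j}|\le6$ and $|t_{-j+1}|\le6$ on $E$.

\step{Step 1: Boxes.}
For a state with function $F_{\omega,\zeta}$, put
$$\ell=\re\omega_1,\qquad\bar y=(\omega/\ell,\zeta)\in\bc^8,\qquad\bar t=t/\ell.$$
Thus $t+\re F=\ell(\bar t+\re F_{\bar y})$. We separate $\ell$ from the other coordinates because changing it does not change the equation.

Fix a small $\kappa>0$. Partition these states into \emph{$j$-boxes}, using a grid of mesh $\kappa q^j$ for $(\bar y,\bar t)$ and a grid of mesh $j^{-4}$ for $\ell$. Let $Q_j$ be the $j$-box of $x_{-j}$.

Fix $C_1$ with $e^{C_1}>\#\cA$. For a $j$-box $Q$, let $\cW_Q$ be the set of $w\in\cA^j$ such that some $x\in Q$ has $p_w(x)\ge e^{-C_1j}$ and $|t^w(x)|\le R$. By \eqref{law},
\begin{equation}\label{typical}
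\bP_E(w_j\notin\cW_{Q_j})\ll e^{-C_1j}(\#\cA)^j\longrightarrow0.
\end{equation}

Let $w\in\cW_Q$. By \eqref{tw}, the oscillation of $t^w$ on $Q$ is $O(\kappa)+o(1)$. We choose $\kappa$ so that, for large $j$,
\begin{equation}\label{osc}
|t^w(x)-t^w(x')|\le\tau_0/2\qquad\text{for }x,x'\in Q.
\end{equation}
At a point where $p_w\ge e^{-C_1j}$, the argument of $\chi$ in each of the $j$ factors is at least $1/(C_1j)$. By \eqref{model}, these arguments vary by $O(j^{-4})$ on $Q$. So $p_w$ is positive on $Q$, and its natural logarithm varies by $O(j\cdot j^2\cdot j^{-4})$. Consequently
\begin{equation}\label{product}
p_w\,e^{-|t^w|}\ \text{ varies by a factor of at most $2$ on }Q.
\end{equation}

\step{Step 2: The future branches.}
Under $\bP_E$, the law of $(x_{-k},w_k)$ has a density $\phi(x,w)\le1$ with respect to the product of $\nu'=\bP(E)^{-1}\nu_{-k}|_{\{|t|\le6\}}$ and counting measure. The mass of $\nu'$ is $O(\theta^{-k})$. With $\phi(x)=\sum_w\phi(x,w)$, Jensen's inequality gives
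\begin{equation}\label{entropy}
H(w_k\mid x_{-k})\ge\int\phi(x)\log\phi(x)\,d\nu'\ge k(\sigma-\e)-O(1).
\end{equation}
By the chain rule, $\sum_{j\le k}H(a_{-j}\mid Q_j)\ge k(\sigma-\e)-O(1)$.

Since $|t_{-j+1}|\le6$, condition (A3), applied to any one state of $Q_j$, shows that $a_{-j}$ has at most $q^{-\sigma-\e}$ possible values given $Q_j$. Its conditional entropy on each box is thus at most $\sigma+\e$.

Put $N=\lfloor q^{-\sigma+b}\rfloor$. Call a $j$-box \emph{narrow} if some $N$ letters carry at least half of the conditional law of $a_{-j}$. On a narrow box the entropy is at most
$$\log2+\tfrac12(\sigma-b)+\tfrac12(\sigma+\e)\le\sigma+\e-b/3.$$
It follows that
\begin{equation}\label{future}
\limsup_{k\to\infty}\frac1k\sum_{j\le k}\bP_E(Q_j\text{ is narrow})\le\frac{6\e}b=0.006\,\sigma.
\end{equation}

\step{Step 3: The past branches.}
Let $Y_j$ be the cell containing $\bar y_{-j}$ in a grid of mesh $\kappa q^{j+2}$. We claim that, given $(Q_j,Y_j)$, there are at most $q^{-2\e}$ possibilities for $(a_{-j-1},Q_{j+1})$.

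By \eqref{model}, the letter $a=a_{-j-1}$ has $\zeta_a$ within $4q$ of the $\zeta$-coordinate of $x_{-j}$. So (A5) leaves at most $q^{-\e}$ choices for $a$. Fix $a$. Inverting \eqref{model} expresses $\bar y_{-j-1}$ and $\ell_{-j-1}/\ell_{-j}$ as $O(1/q)$-Lipschitz functions of $\bar y_{-j}$. They are therefore known to within $O(\kappa q^{j+1})$, and so is
$$\bar t_{-j-1}=q\,\bar t_{-j}\,\ell_{-j}/\ell_{-j-1}-\re F_{\bar y_{-j-1}}(c_a).$$
Also, $\ell_{-j-1}$ is known to within $O(j^{-4})$. All these constants are absolute, which proves the claim.

The claim gives
$$H(Q_{j+1},w_{j+1})\le H(Q_j,w_j)+H(Y_j\mid Q_j,w_j)+2\e.$$
Moreover $H(Q_k,w_k)\ge H(w_k)\ge k(\sigma-\e)-O(1)$ by \eqref{entropy}. Summing over $j$, we get
$$\sum_{j\le k}H(Y_j\mid Q_j,w_j)\ge k(\sigma-3\e)-O(1).$$

Let $P_j$ be the probability that two copies $x,x'$ of $x_{-j}$, conditionally independent given $(Q_j,w_j)$, satisfy
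\begin{equation}\label{far}
|\bar y-\bar y'|\ge\kappa q^{j+2}.
\end{equation}
Given $Q_j$, the cell $Y_j$ has at most $(q^{-2}+2)^{16}\le q^{-33}$ values. If \eqref{far} fails, the cell of $x'$ leaves at most $3^{16}$ values for the cell of $x$. Conditioning on the independent copy does not change entropy, so
$$H(Y_j\mid Q_j,w_j)\le\log(2\cdot3^{16})+33P_j\le\e+33P_j.$$
Hence
\begin{equation}\label{past}
\liminf_{k\to\infty}\frac1k\sum_{j\le k}P_j\ge\frac{\sigma-4\e}{33}\ge0.03\,\sigma.
\end{equation}

\step{Step 4: Combining pasts and futures.}
Perform the following experiment, with all laws taken under $\bP_E$. Choose $(Q,w^0)$ with the law of $(Q_j,w_j)$. Then choose, independently,
\begin{itemize}
\item states $x=(y,t)$ and $x'=(y',t')$ with the law of $x_{-j}$ given $(Q_j,w_j)=(Q,w^0)$;
\item words $w^1,\dots,w^{N+1}$ with the law of $w_j$ given $Q_j=Q$.
\end{itemize}
If $Q$ is not narrow, the first letters of $w^1,\dots,w^{N+1}$ are distinct with probability at least $2^{-N}$. So by \eqref{future} and \eqref{past}, for infinitely many $j$, with probability at least $2^{-N}\sigma/50$ these letters are distinct and \eqref{far} holds.

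Let $\mathcal N$ be a set of states with $\bP(\mathcal N)\le\xi^2$, where $0<\xi<1$. We claim that, for each $i$,
\begin{equation}\label{coupling}
\operatorname{Prob}\bigl(w^i\notin\cW_Q\ \text{ or }\ x\cdot w^i\in\mathcal N\bigr)\le5\xi/\bP(E)+o(1),
\end{equation}
and likewise for $x'$. For $i=0$ this follows from \eqref{typical}, as $x\cdot w^0$ has law $\bP_E$.

Let $i\ge1$. By \eqref{typical} we may assume $w^0,w^i\in\cW_Q$. At a cost of $\xi/\bP(E)$ we may also assume $\bP(E\mid Q_j=Q)\ge\xi$. Let $\bP^Q$ be the restriction of \eqref{law} to $Q\times\cW_Q$. By \eqref{product}, the product of the two marginals of $\bP^Q$ is at most $4\,\bP(Q_j=Q)\,\bP^Q$. Given $Q$, the variables $x$ and $w^i$ are independent. So, on the remaining event, the law of $(x,w^i)$ is at most $4(\xi\,\bP(E))^{-1}\sum_Q\bP^Q$. This proves \eqref{coupling}.

By Lusin's theorem there is a compact set $E'\subset\hat\cY$, of probability as close to $1$ as we like, on which \eqref{equiv} holds and $y\mapsto e^{-|t|}m_y$ is weakly continuous. Apply \eqref{coupling} to $\mathcal N=(\hat\cY-E')\times\br$. For infinitely many $j$ we obtain an outcome in which:
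\begin{itemize}
\item $x\cdot w^0\in E$, and \eqref{far} holds;
\item $w^1,\dots,w^{N+1}$ have distinct first letters;
\item $w^i\in\cW_Q$ and $y\cdot w^i,\ y'\cdot w^i\in E'$ for $0\le i\le N+1$.
\end{itemize}

\step{Step 5: The drift.}
For these outcomes, put
\begin{equation}\label{tau}
\tau_i=t^{w^i}(x)-t^{w^0}(x)=\ell q^{-j}\re\bigl(F_{\bar y}(c_{w^i})-F_{\bar y}(c_{w^0})\bigr)\qquad(1\le i\le N+1),
\end{equation}
and define $\tau_i'$ from $x'$ in the same way. By \eqref{osc}, these numbers are bounded and $|\tau_i-\tau_i'|\le\tau_0$. By \eqref{equiv}, both $m_{y\cdot w^i}$ and $m_{y\cdot w^0}$ are proportional to affine images of $m^j_y$. Thus $m_{y\cdot w^i}$ is proportional to the translate of $m_{y\cdot w^0}$ by $\tau_i$. The same holds for $y'$ and $\tau_i'$.

Pass to a subsequence of $j$ along which the first letters are constant and all the bounded quantities below converge. The points $y\cdot w^i$ and $y'\cdot w^i$ share their last $j$ letters, and by \eqref{model} their parameters differ by $O(j^{-4})$. So they have a common limit $y^i\in E'$, and $y^0$ lies in the projection of $E$. By continuity, $m_{y^i}$ is proportional to the translate of $m_{y^0}$ by $\lim\tau_i$, and also to its translate by $\lim\tau_i'$. Therefore
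$$\lim(\tau_i-\tau_i')\in T_{y^0}\cap[-\tau_0,\tau_0]=\{0\}.$$

Let $F=F_{\omega,\zeta}\in\cY$ be the limit of the functions of the states $x$, and let $c^i=\lim c_{w^i}$. By \eqref{far}, the bounded vectors $q^{-j}(\bar y-\bar y')$ have a non-zero limit. Hence
$$q^{-j}(F_{\bar y}-F_{\bar y'})\longrightarrow G=\sum_l(\alpha_lZ_l+\beta_lZ_l^2)\ne0$$
uniformly on $\DD$. The normalization of $\bar y$ gives $\re\alpha_1=0$, so $G$ is not a real multiple of $F$.

Since $\tau_i$ is bounded, \eqref{tau} gives $\re F(c^i)=\re F(c^0)$. Since $\tau_i/\ell-\tau_i'/\ell'\to0$, it also gives $\re G(c^i)=\re G(c^0)$. But $c^i\in g_a(\overline\DD)$, where $a$ is the first letter of $w^i$. So one level set of $(\re F,\re G)$ meets $g_a(\overline\DD)$ for $N+1$ letters, contradicting (A4).
\end{proof}

\begin{cor}\label{record}
There is $J$ with the following property. If $\|\nu\|<\infty$ and $\theta^{-k}\|L^k\nu\|\le\theta^{-J}\|L^J\nu\|$ for all $0\le k\le J$, then $\|L^{J+1}\nu\|\ge\theta\|L^J\nu\|$.
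\end{cor}

\begin{proof}
Otherwise there is a counterexample $\nu^J$ for every $J$, which we normalize by $\|L^J\nu^J\|=1$. For fixed $j$ and $J>j$, the measures $e^{-|t|}L^{J-j}\nu^J$ have mass at most $\theta^{-j}$. They are tight by \eqref{tight}. By a diagonal argument, we may assume that they converge weakly for every $j$, say to $e^{-|t|}\nu_{-j}$.

The operator $L$ is continuous for this convergence, because each function $p_a(x)e^{|t|-|t^a(x)|}$ is bounded and continuous. So $(\nu_{-j})$ satisfies the hypotheses of Proposition \ref{ancient}, and $\|L\nu_0\|\le\theta$. This contradicts \eqref{flat}.
\end{proof}

\subsection*{Proof of Theorem \ref{zeros}}
Consider the continuous functions
$$A_n(x)=\theta^{-n}\|L^n\delta_x\|=\theta^{-n}\sum_{w\in\cA^n}p_w(x)e^{-|t^w(x)|}.$$
The functions $A_0,\dots,A_J$ are bounded by a constant $C\ge1$. Choose $y_*\in\hat\cY$ with function $z_1+\dots+z_4$. By \eqref{flat}, $\int A_n(y_*,t)\,dt\ge2^n$. By \eqref{tw}, the part of this integral over $|t|\ge6$ tends to $0$. So $A_n(y_*,t_*)>C$ for some $n$ and $t_*$. By continuity, $A_n>C$ on a neighborhood $U$ of $(y_*,t_*)$.

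Let $x\in U$, and let $m$ maximize $A_m(x)$ over $0\le m\le n$. Then $m>J$. Corollary \ref{record}, applied to $L^{m-J}\delta_x$, gives $A_{m+1}(x)\ge A_m(x)$. Hence $A_{m+1}(x)$ again dominates all earlier terms. By induction, $A_k(x)\ge1$ for all $k\ge m$.

So for each such $k$, some $w\in\cA^k$ has $|t^w(x)|=O(k)$, that is,
$$|t+\re F(c_w)|=O(kq^k).$$
Any accumulation point of these $c_w$ is a zero of $t+\re F$ in $\La^4\cap\DD$. Finally, if $\e_*$ is small, then $F=\Phi-\Phi(0)$ and $t=\re\Phi(0)$, with the past of $y_*$, define a state in $U$. \qed

\section{Self-joinings and Proof of Theorem \ref{main}}

Let $\Ga,\rho,f$ be as in Theorem \ref{main}, and consider the self-joining
$$\Ga_\rho=\{(\ga,\rho(\ga)):\ga\in\Ga\}<\PSL_2(\bc)\times\PSL_2(\bc).$$
We need the following facts of Kim and Oh. They use neither finite generation nor any hypothesis on $\Omega$.

\begin{lemma}[{\cite[Theorem 2.1, Lemmas 4.1 and 4.2, and (4.2)]{KO1}}]\label{ko}
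If $\rho$ is the conjugation by $g$, then $f=g|_\La$. If $\rho$ is not a conjugation, then:
\begin{enumerate}
\item $\Ga_\rho$ is Zariski dense, and its limit set is the graph of $f$;
\item there is $\xi_0\in\La$ such that every circle through $\xi_0$ has dense $\Ga$-orbit in $\mathcal C_\La$.
\end{enumerate}
\end{lemma}

Part (2) is the projection to the first factor of their theorem on dense orbits of tori.

\subsection*{Proof of Theorem \ref{main}}
The two alternatives exclude each other. Suppose that $\rho$ is not a conjugation, and let $\mathcal B$ be the set of circles in alternative (2). It is $\Ga$-invariant. So it suffices to find a circle through $\xi_0$ in its closure.

After conjugating $\Ga$ and $\rho$, we may assume that $\xi_0=0$, $\infty\in\La$, $f(0)=0$ and $f(\infty)=\infty$. Put
$$\operatorname{cr}(z)=\frac{(z_1-z_2)(z_3-z_4)}{(z_1-z_3)(z_2-z_4)},\qquad X(z)=\frac{(z_1-z_2)(z_3-z_4)}{z_1z_2}.$$
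Fix $\ga_1,\dots,\ga_4\in\Ga$ such that the points $\xi_l=\ga_l(0)$ are distinct and different from $0,\infty$. Near $\xi=(\xi_1,\dots,\xi_4)$, choose a branch $\Psi=-i\log X$. All four partial derivatives of $\Psi$ are non-zero at $\xi$.

\step{Step 1: Four small discs.}
Let $\e>0$ be small. For $s>0$ small enough, Corollary \ref{similar} provides elements
$$k_l=\ga_l\circ h_{\lambda_l}\in\Ga,\qquad\lambda_l=\frac s{\partial_l\Psi(\xi)\,\ga_l'(0)}.$$
Put $k=(k_l)_l$. Then $k(\overline\DD)$ lies within $O(\e)$ of $\xi$, and $\nabla(s^{-1}\Psi\circ k)=\one+O(\e)$ on $\DD$. We take $\e$ so small that this last error is at most $\e_*/2$. Choose real numbers $\varphi,\varphi'$ with
$$s^{-1}\bigl(\varphi+\re\Psi(k(0))\bigr)=t_*,\qquad\varphi'+\arg X\bigl(f(\xi_1),\dots,f(\xi_4)\bigr)=\pi/2.$$

\step{Step 2: A concyclic quadruple.}
By \eqref{steer}, applied to $\Ga_\rho$, there are $g_n=[c_n,\mu_n,\zeta_n]\in\Ga$ with $\rho(g_n)=[c_n',\mu_n',\zeta_n']$ such that all six parameters tend to $0$, while
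$$\mu_n/|\mu_n|\to e^{i\varphi},\qquad\mu_n'/|\mu_n'|\to e^{i\varphi'}.$$
Uniformly for $z$ near $\xi$,
\begin{equation}\label{cr}
|\mu_n|^{-1}\operatorname{cr}(z_1,z_2,g_nz_3,g_nz_4)\longrightarrow e^{i\varphi}X(z).
\end{equation}
For a suitable branch of the logarithm, the functions
$$\Phi_n(z)=-is^{-1}\log\Bigl(|\mu_n|^{-1}\operatorname{cr}(k_1z_1,k_2z_2,g_nk_3z_3,g_nk_4z_4)\Bigr)$$
therefore converge to $s^{-1}(\varphi+\Psi\circ k)$ in $C^1(\overline\DD)$. For large $n$, Theorem \ref{zeros} gives a zero of $\re\Phi_n$ in $\La^4\cap\DD$. Let $\eta\in\La^4$ be its image under $k$. The four distinct limit points
$$\eta_1,\quad\eta_2,\quad g_n\eta_3,\quad g_n\eta_4$$
have positive cross ratio, and so lie on a circle $C$.

\step{Step 3: Its image.}
The images of these points are $f(\eta_1)$, $f(\eta_2)$, $\rho(g_n)f(\eta_3)$ and $\rho(g_n)f(\eta_4)$. We use the analogue of \eqref{cr} for $\rho(g_n)$, together with the continuity of $f$. If $\e$ is small and $n$ is large, the argument of the cross ratio of the images is within $\pi/4$ of $\pi/2$. Hence the images are not concyclic, and $C\in\mathcal B$.

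Now let $\e\to0$, taking $n$ large for each $\e$. The circles $C$ converge to the circle through $\xi_1,\xi_2$ and $0=\xi_0$, as required. \qed

\section{Limit sets without concyclic quadruples}

It remains to prove Theorem \ref{sharp}. We use the following standard facts.
\begin{itemize}
\item The space $\mathcal S_m$ is connected, and the critical exponent $\delta(\tau)$ is continuous in $\tau\in\mathcal S_m$. It equals the box dimension of the limit set \cite{Su}.
\item The limit set is parametrized by the boundary of the free group: $\eta\mapsto\xi_\eta(\tau)$ for $\eta\in\partial F_m$. This is a holomorphic motion in $\tau$.
\item By the $\lambda$-lemma (\cite{MSS}, \cite{BR}), for each $\beta<1$ the maps $\xi_\eta(\tau_0)\mapsto\xi_\eta(\tau)$ are uniformly $\beta$-H\"older for $\tau$ near $\tau_0$.
\end{itemize}
For a quadruple $\boldsymbol\eta$ of distinct points of $\partial F_m$, let $\operatorname{cr}_{\boldsymbol\eta}:\mathcal S_m\to\bc-\{0,1\}$ be the cross ratio of the corresponding limit points.

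\begin{lemma}\label{nonconstant}
The holomorphic function $\operatorname{cr}_{\boldsymbol\eta}$ is not constant.
\end{lemma}

\begin{proof}
After translating by an element of $F_m$, we may assume that three of the four points begin with distinct letters. Keep the fixed points of the generators in place, and let their multipliers tend to $0$. Each $\xi_\eta$ tends to the attracting fixed point of the first letter of $\eta$.

If two first letters agree, the cross ratio tends to $0$, $1$ or $\infty$, a value it never takes. Otherwise it tends to the cross ratio of four of the fixed points, which we may prescribe freely.
\end{proof}

\subsection*{Proof of Theorem \ref{sharp}(1)}
By Lemma \ref{nonconstant}, the real analytic function $\phi_{\boldsymbol\eta}=\im\operatorname{cr}_{\boldsymbol\eta}$ vanishes to finite order at each of its zeros. So each zero is a regular zero of some derivative $\partial^\alpha\phi_{\boldsymbol\eta}$, $|\alpha|\ge0$, in local real coordinates.

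Let $\delta(\tau_0)<1/4$, and fix $d$ with $4\delta(\tau_0)<d<1$. Let $U$ be a small coordinate ball about $\tau_0$, and let $\mathcal E$ be a compact set of quadruples of distinct points. By the H\"older property, $\mathcal E$ is covered by $O(\e^{-d})$ sets, on each of which $\operatorname{cr}_{\boldsymbol\eta}$ varies by at most $\e$ in the supremum norm over $2U$. By Cauchy's estimates, each derivative then varies by $O(\e)$ over $U$.

Fix $\alpha$ and $c>0$. Consider the set of $\tau\in U$ at which $\partial^\alpha\phi_{\boldsymbol\eta}=0$ and $|d\,\partial^\alpha\phi_{\boldsymbol\eta}|\ge c$ for some $\boldsymbol\eta\in\mathcal E$. It is covered by $O(\e^{-d})$ sets of the form
$$\{\tau\in U:|\psi|\le C\e,\ |d\psi|\ge c/2\},$$
where the functions $\psi$ are bounded in $C^2$. Each of these sets has measure $O(\e)$. Letting $\e\to0$ shows that the set in question is null. A countable union over $\alpha,c,\mathcal E$ and $U$ completes the proof. \qed

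\subsection*{Proof of Theorem \ref{sharp}(2)}
We form an infinite free product with controlled exponent, in the spirit of \cite{Pa}. The generators $g_i$ will satisfy the open ping-pong condition
\begin{equation}\label{pingpong}
g_i(\bS^2-U_i^-)\subset U_i^+
\end{equation}
for open round discs $U_i^\pm$ with disjoint closures.

At stage $k$ we construct the discs $U_i^\pm$ for $i\le2k$, a further open disc $V_k$ whose closure is disjoint from theirs, an integer $n_k$, and a compact set $\mathcal K_k\subset\mathcal S_{2k}$ with non-empty interior. The discs $U_{2k-1}^\pm$, $U_{2k}^\pm$ and $V_k$ will lie in $V_{k-1}$, and $\mathcal K_k$ will project into $\mathcal K_{k-1}$. We start with any disc $V_0$ and no generators.

For a tuple in $\mathcal K_k$, let $X_k$ be the union of the sets $w\overline{V_k}$ with $|w|<n_k$ and the sets $w\overline{U_i^\pm}$ with $wg_i^{\pm1}$ reduced of length $n_k$. We require of every tuple in $\mathcal K_k$ that:
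\begin{enumerate}
\item[(i)] it satisfies \eqref{pingpong} and has exponent in $(s-1/k,s)$;
\item[(ii)] $X_k$ has no four concyclic points at mutual distances at least $1/k$.
\end{enumerate}

\step{Step 1: The induction.}
Take a tuple in the interior of $\mathcal K_{k-1}$. Adjoin the generators of a classical Schottky group of rank two with exponent in $(s-1/k,s)$; a suitable Fuchsian pair of pants will do. Adjoin also an auxiliary loxodromic element $g$. Conjugate the two new factors so that their ping-pong discs shrink towards two distinct points of $V_{k-1}$.

Let $s'<s$ exceed the exponents of all the factors. For each factor, sum $\sup|h'|^{s'}$ over its non-trivial elements $h$, where the supremum of the spherical derivative is taken over the discs of the other factors. This sum stays bounded for the old factor, and tends to $0$ for the two new ones. By the chain rule, the Poincar\'e series of the free product eventually converges at $s'$. So its exponent is less than $s\le1/4$.

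By part (1), after an arbitrarily small perturbation its limit set $\La'$ has no four concyclic points. Let $z$ be the attracting fixed point of $g$. Discard $g$, and let $\Ga_k$ be the group generated by the remaining $2k$ elements. Then $\La'$ contains both the limit set of $\Ga_k$ and the orbit $\Ga_kz$.

Choose $n_k$ large, then a small disc $V_k\ni z$, and then a small compact neighborhood $\mathcal K_k$ of the tuple. In this way $X_k$ lies in an arbitrarily small neighborhood of $\La'$. Then (ii) holds by compactness, and (i) holds by continuity of the exponent.

\step{Step 2: The group.}
By compactness there is a sequence $(g_i)$ whose first $2k$ terms lie in $\mathcal K_k$ for every $k$. By \eqref{pingpong}, it freely generates a Kleinian group $\Ga$.

Fix $k$ and a point $z$ outside $V_k$ and all the discs $U_i^\pm$. With finitely many exceptions, a reduced word either begins with $n_k$ letters of index at most $2k$, or has a letter of larger index among its first $n_k$ letters. In both cases it maps $z$ into $X_k$. Hence $\La\subset X_k$ for every $k$.

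By (ii), no four points of $\La$ are concyclic. In particular $\Ga$ is Zariski dense. By Lemma \ref{ifs}, $\delta_\Ga$ is the supremum of the exponents of the finitely generated subgroups of $\Ga$. So $\delta_\Ga=s$ by (i).

\step{Step 3: The representation.}
Vary $g_1$ holomorphically over a small disc, with non-constant trace and keeping \eqref{pingpong}. Leave the other generators fixed. The resulting representations are discrete and faithful, and the attracting fixed points of the elements of $\Ga$ move holomorphically and injectively. The $\lambda$-lemma extends this motion to $\La$, and so provides boundary maps.

Choose a representation $\rho$ in this family, close to the inclusion, with $|\operatorname{tr}\rho(g_1)|\ne|\operatorname{tr}g_1|$. It is not a conjugation. It is Zariski dense, since four given non-concyclic points remain so under a small motion. Every circular slice of $\La$ has at most three points, and is therefore mapped into a circle. \qed

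\end{document}
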